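\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\FP}{\mathbf{P}}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\jv}{\langle v\rangle}
\newcommand{\ju}{\langle u\rangle}
\newcommand{\jt}{\langle t\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

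\begin{document}

\title{The Lenard--Balescu Equation with Coulomb Interaction in $\T^3_x$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct unique global classical solutions near the Maxwellian for the spatially inhomogeneous Lenard--Balescu equation with Coulomb interaction in a periodic box. The dielectric function never vanishes, and the solutions relax at the rate $\exp(-\la(t\log t)^{2/3})$.
\end{abstract}

\setcounter{tocdepth}{1}
\maketitle
\tableofcontents

\section{Introduction}

This paper is about the spatially inhomogeneous Lenard--Balescu equation
\begin{equation}\label{LB}
\pa_tF+v\cdot\na_xF=\na_v\cdot\int_{\R^3}B(v,v_*)\{F(v_*)\na_vF(v)-F(v)\na_{v_*}F(v_*)\}\,dv_*,
\end{equation}
with $F|_{t=0}=F_0$. The unknown $F(t,x,v)\ge0$ is a density of charged particles, with $x\in\T^3=(\R/2\pi\mathbb Z)^3$ and $v\in\R^3$. The Coulomb collision kernel is
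\begin{equation}\label{kernel}
B(v,v_*)=\int_{|k|\le k_0}\frac{k\otimes k}{|k|^4}\,\frac{\boldsymbol\delta(k\cdot(v-v_*))}{|\varepsilon(k,v)|^2}\,dk .
\end{equation}
It depends on $F(t,x,\cdot)$ through the dielectric function
\begin{equation}\label{diel}
\varepsilon(k,v)=1+\frac1{|k|^2}\int_{\R^3}\frac{k\cdot\na_{v_*}F(v_*)}{k\cdot(v-v_*)+i0}\,dv_* .
\end{equation}
The customary cutoff $k_0>0$ removes wide angle collisions. There is no cutoff at small wave numbers. All physical constants are set to one, and we write
\[
F=\mu(1+h),\qquad \mu(v)=(2\pi)^{-3/2}e^{-|v|^2/2}.
\]

We express the equation for $h$ through the Radon transform. For $(\omega,u)\in Z=\mathbb S^2\times\R$ let
\[
\CR f(\omega,u)=\int_{\omega\cdot v=u}f,\qquad
\CR^*q(v)=\int_{\mathbb S^2}q(\omega,\omega\cdot v)\,d\omega,\qquad A[q]=\CR^*[q\,\omega\otimes\omega].
\]
With $m(u)=(2\pi)^{-1/2}e^{-u^2/2}$ we have $\CR(\mu f)=m\,Sf$, where
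\[
Sf(\omega,u)=\frac1{2\pi}\int_{\omega^\perp}f(u\omega+y)\,e^{-|y|^2/2}\,dy .
\]
A prime stands for $\pa_u$, $\na$ stands for $\na_v$, and $\CH q(u)=\mathrm{p.v.}\int q(u_*)(u-u_*)^{-1}du_*$. For $k=|k|\omega$ and $u=\omega\cdot v$, formula \eqref{diel} reads
\begin{equation}\label{Psi}
\varepsilon=1+|k|^{-2}\Psi(\omega,u),\qquad \Psi=(\CH-i\pi)(\CR F)' .
\end{equation}
Put
\[
\psi=Sh,\quad p=\log(1+\psi),\quad \CJ(\Psi)=\int_0^{k_0}\frac{r^3\,dr}{|r^2+\Psi|^2},\quad a=m(1+\psi)\CJ(\Psi).
\]
Polar coordinates in \eqref{kernel} turn \eqref{LB} into
\begin{equation}\label{heq}
\pa_th+v\cdot\na_xh=(\na-v)\cdot\big\{A[a]\na h-(1+h)\CR^*[\omega\,ap']\big\}.
\end{equation}
We work with \eqref{heq} from now on. Replacing $\CJ$ by a constant gives the Landau equation.

\subsection{Previous Results and Our Approach}
The collision operator in \eqref{LB} goes back to Lenard \cite{Le} and Balescu \cite{Ba}. Its Landau approximation has a well developed theory near equilibrium. See Guo \cite{G1} and Strain--Guo \cite{SG}, and, with a self-consistent field, Guo \cite{G2} and Strain--Zhu \cite{SZ}.

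Much less is known when screening is kept. The linearized homogeneous Coulomb equation was studied by Merchant--Liboff \cite{ML} and by Strain \cite{S}. Strain proved coercivity and decay, and found that at $F=\mu$ the kernel \eqref{kernel} grows like an inverse Maxwellian in some directions. Duerinckx--Winter \cite{DW} treated the non-linear homogeneous equation for smooth integrable potentials, for which $|\varepsilon|$ is bounded below near equilibrium. For the Coulomb interaction they listed even local well-posedness near $\mu$ as open. Jung--Nguyen \cite{JN} recently extended the global result of \cite{DW} to the inhomogeneous equation in a periodic box, again for regular potentials.

We solve the inhomogeneous problem for the Coulomb interaction. For large $|u|$ one has $\operatorname{Re}\Psi\sim-u^{-2}$, so $\varepsilon$ is kept away from zero only by
\[
\operatorname{Im}\Psi=\pi m\,\{u(1+\psi)-\psi'\}.
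\]
We must therefore propagate \emph{pointwise} bounds $|h|\ll1$ and $|\na h|\ll\jv$ at all velocities. Free streaming works against this. It creates velocity gradients of size $t$, which reach the size $|v|$ long before the collision time, roughly $|v|^3$.

Our scheme is that of \cite{SZ}. There a strongly weighted energy satisfies
\[
\tfrac{d}{dt}\CE+\CD\lesssim g(t)\,\CE ,
\]
and a second energy inequality shows that $g$ is integrable. The weak dissipation in the second inequality is turned into decay by splitting the velocities at a radius that grows with time (see also \cite{C,SG}). The first energy pays for the large velocities. Here $\CE$ is a polynomially weighted norm of $h$ itself, and the second energy has the weight $\mu$. Its decay makes $h$ negligible for $|v|\ll(t\log t)^{1/3}$. Outside this ball the non-local terms give $g(t)\approx t^{-1}(\log t)^{-2}$, which is just integrable. Both logarithms are produced by the screening.

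Three more ingredients deal with the dependence on $x$.
\begin{itemize}
\item We commute with $Y=t\na_x+\na_v$ and use enhanced dissipation, as in \cite{CLN}. The diffusivity is about $|v|^{-3}$, so the dependence on $x$ is damped at time $t\approx|v|$, exactly when the gradients become dangerous.
\item As in \cite{G2,SZ}, the weight decreases with the number of derivatives. Here this controls the non-local coefficients at top order.
\item Our energy does not bound $\|h\|_\infty$, and velocity rotations do not commute with transport. However, the dissipation controls one full angular derivative, and $\CR$ commutes with rotations. This puts the non-local source in $L^1_tL^\infty_{x,v}$, and the maximum principle applies.
\end{itemize}
Radon transforms were already used for this equation in \cite{DW}.

\subsection{Notation}
We write $\|\cdot\|$ for the $L^2$ norm on $\T^3\times\R^3$ or on $\T^3\times Z$, and $B(v)$ for the unit ball about $v$. A function of $r\ge0$ is evaluated at $r=|v|$ on $\R^3$ and at $r=|u|$ on $Z$. With $\langle r\rangle=(1+r^2)^{1/2}$ and $\delta=1/200$, let
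\[
\rho=\langle r\rangle^{-3},\quad \nu=\rho\log(e+r),\quad w_n=\langle r\rangle^{-3/4-\delta n},\quad \tau=(1+t^3\rho)^{1/3}.
\]
For $I=(\alpha,\beta)$ let $\pa^I=\pa_x^\alpha Y^\beta$, where $Y=t\na_x+\na_v$ on $\T^3\times\R^3$ and $Y=t\na_x+\omega\pa_u$ on $\T^3\times Z$. Then $\pa^I$ commutes with $\pa_t+v\cdot\na_x$, $\CR$, $\CR^*$ and $\CH$. We use the pointwise quantity
\[
|f|_n=\sum_{|I|\le n}\tau^{|\alpha|}|\pa^If| .
\]
Since $t\le\langle r\rangle\tau$,
\begin{equation}\label{dv}
|\na f|_n\lesssim\jv|f|_{n+1},\qquad |q'|_n\lesssim\ju|q|_{n+1}.
\end{equation}
We denote by $\Omega$ the generators of rotations of $v$, or of $\omega$, at fixed $x$. They commute with $\CR^*$ and $S$.

If $q=q(u)$, then $\CR^*q=\frac{2\pi}{|v|}\int_{-|v|}^{|v|}q\,du$. Thus $\CR^*[\ju^{-1}]\approx\nu\jv^2$. Likewise, for a vector $e$ with components $e_\parallel,e_\perp$ relative to $v$,
\begin{equation}\label{sig}
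|e|_\sigma^2:=A[\rho]e\cdot e\approx\nu|e_\parallel|^2+\jv^{-1}|e_\perp|^2 .
\end{equation}
By its definition, this norm changes by a bounded factor when $v$ moves a bounded distance.

Fix $N\ge10^4$ and put $W_I=w_{|I|}\tau^{|\alpha|}$. The energy and the dissipation are
\begin{gather*}
\CE(f)=\sum_{|I|\le N}\|W_I\pa^If\|^2\approx\sum_{n\le N}\|w_n|f|_n\|^2,\qquad \CD(f)=\sum_{|I|\le N}\CD_I(f),\\
\CD_I(f)=\iint W_I^2\big(|\na\pa^If|_\sigma^2+\nu|\pa^If|^2\big)\,dv\,dx .
\end{gather*}
We also set
\[
\tn{f}=\CE(f)^{1/2}+\|\jv^{1/8}f\|_\infty,\qquad \CG(f)=\sum_{|\alpha|\le N}\|\sqrt\mu\,\pa_x^\alpha f\|^2 .
\]
Unless stated otherwise, the constants $C,\la>0$ and those in $\lesssim$ and $\approx$ depend only on $N$ and $k_0$.

\subsection{Main Theorem}

\begin{theorem}\label{main}
Let $k_0>0$ and $N\ge10^4$. There are $\theta_0,\theta_1>0$ with the following property. Suppose that $F_0=\mu(1+h_0)$ satisfies
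\begin{equation}\label{cons}
\iint(1,v,|v|^2)\,\mu h_0\,dv\,dx=0
\end{equation}
and
\[
\epsilon:=\|\jv^{1/8}h_0\|_\infty+\sum_{|\alpha|+|\beta|\le N}\|w_{|\alpha|+|\beta|}\pa_x^\alpha\pa_v^\beta h_0\|\le\theta_0 .
\]
Then \eqref{LB} has a global classical solution $F=\mu(1+h)>0$, and
\begin{equation}\label{bound}
\sup_{t\ge0}\tn{h(t)}^2+\int_0^\infty\CD(h)\,dt\le C\epsilon^2 .
\end{equation}
It is the only solution with $\sup_t\tn{h(t)}\le\theta_1$.

(1) For all $t,x,\omega,u$ we have $\Psi\notin(-\infty,0]$. In particular $\varepsilon$ never vanishes.

(2) For all $t\ge0$,
\begin{equation}\label{rate}
\sum_{|\alpha|\le N}\big\|\mu^{-1/2}\pa_x^\alpha(F(t)-\mu)\big\|\le C\epsilon\exp\big(-\la\,(t\log(e+t))^{2/3}\big).
\end{equation}
\end{theorem}

\begin{remark}
The usual class $F_0=\mu+\sqrt\mu f_0$, with $f_0$ small in $H^N$, is too large for this equation. Let $\chi\ge0$ be a bump function and take $F_0=\mu+\mu(Re_1)^{3/4}\chi(v-Re_1)$. Then $f_0\to0$ as $R\to\infty$. But $(\CR F_0)'(e_1,\cdot)$ has a zero near $u=R$, where $\operatorname{Re}\Psi\sim-R^{-2}$, and there $\CJ=\infty$.

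Because our norm fixes the Maxwellian tail of $F_0$, condition \eqref{cons} is a true restriction and not a normalization. We do not include a mean field force in \eqref{LB}, and we have not tried to lower $N$.
\end{remark}

Section \ref{sec:loc} estimates the coefficients of \eqref{heq} and constructs local solutions. Section \ref{sec:decay} proves decay in the norm $\CG$. Section \ref{sec:energy} uses this decay to obtain energy inequalities with integrable coefficients, and Section \ref{sec:proof} concludes. The Radon transform bounds are proved in Appendix \ref{app}.

\section{Local in time solutions}\label{sec:loc}

\subsection{Basic estimates}

\begin{lemma}\label{radon}
Let $W=W(r)>0$. If $W/w_0$ is non-increasing, then
\begin{equation}\label{R1}
\|W\CR^*[q']\|\lesssim\|Wq\|,\qquad \|W\CR^*q\|\lesssim\|\ju Wq\| .
\end{equation}
If $|W'|\lesssim W$, then for each fixed $l$, with $y=v-u\omega$,
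\begin{equation}\label{R2}
\|\ju W\,S(\langle y\rangle^l|f|)\|+\|W(Sf)'\|\lesssim\|Wf\| .
\end{equation}
\end{lemma}

We also use the following consequence of Fubini's theorem:
\begin{equation}\label{slab}
\int_{B(v_0)}\CR^*|q|\,dv\lesssim\int_{|u-\omega\cdot v_0|\le1}|q|\,d\omega\,du .
\end{equation}

Call a positive function, independent of $x$, \emph{slowly varying} if it changes by a bounded factor when $u$ (or $v$) changes by at most one. The letter $G$ denotes any scalar or vector function of $(u,z)$, with $u\in\R$ and $z$ in a small fixed ball about $0$ in $\R^3$, which is bounded together with each of its derivatives. We write $G_0$ if also $G_0(u,0)=0$.

\begin{lemma}\label{sob}
Uniformly in $t$, and for each fixed $l$,
\begin{align}
|f|_j(x,v)&\lesssim\big\||f|_{j+4}\big\|_{L^2(\T^3\times B(v))},\label{S1}\\
|f(x,v)|&\lesssim\jv^{l-29/30}\sum_{|I|\le4}\big(\|\jv^{-l}\pa^If\|+\|\jv^{-l}\Omega\pa^If\|\big),\label{S2}\\
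|f|_j(x,v)&\lesssim\jv^{\delta j-1/10}\tn f\qquad(j\le202).\label{S3}
\end{align}
Let $W,M_1,M_2$ be slowly varying and $|f_i|\le M_i$. Then for $n\le N$
\begin{align}
\|W|f_1f_2|_n\|&\lesssim\|WM_1|f_2|_n\|+\|WM_2|f_1|_n\|,\label{T1}\\
\|W|G_0(u,z)|_n\|&\lesssim\|W|z|_n\|.\label{T2}
\end{align}
Here \eqref{T1} holds on both $\T^3\times\R^3$ and $\T^3\times Z$.
\end{lemma}

\begin{proof}
Fix a base point, and let $\tau_0$ be the value of $\tau$ there. For $(x',v')$ in the unit ball $\mathcal B$ of $\R^6$ put
\[
f^\flat=f(x_0+\tau_0x'+tv',\,v_0+v'),\qquad
q^\flat=q(x_0+\tau_0x'+tv',\,\omega,\,u_0+\omega\cdot v').
\]
Then $\pa_{x'}^\alpha\pa_{v'}^\beta$ corresponds to $\tau_0^{|\alpha|}\pa^I$. Apply the Moser product and composition inequalities \cite[Chapter 13]{T} in $H^n(\mathcal B)\cap L^\infty$, square, multiply by $W^2$, and integrate over the base point. This gives \eqref{T1} and \eqref{T2}.

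As $\tau_0\ge1$, periodicity gives $\|f^\flat\|_{L^2(\mathcal B)}\lesssim\|f\|_{L^2(\T^3\times B(v_0))}$. So \eqref{S1} follows from $H^4(\mathcal B)\subset L^\infty$, and it also holds without the factors of $\tau$.

For $|v|\ge2$, the ball $B(v)$ meets each sphere about the origin in a cap of solid angle $O(|v|^{-2})$. By H\"older's inequality and $H^1(\mathbb S^2)\subset L^{60}$, the norm $\|g\|_{L^2(B(v))}$ is at most $C|v|^{-29/30}$ times the $L^2$ norm of $(g,\Omega g)$ on the shell containing $B(v)$. This proves \eqref{S2}.

Finally $\|f^\flat\|_\infty\lesssim\langle v_0\rangle^{-1/8}\tn f$ and $\|f^\flat\|_{C^{N-4}}\lesssim\langle v_0\rangle^{3/4+\delta N}\tn f$. Interpolating in $C^j$, with $\vartheta=j/(N-4)\le1/40$, gives the exponent $\delta j-\frac18+\vartheta(\frac78+4\delta)\le\delta j-\frac1{10}$.
\end{proof}

The coefficient $a$ depends on $h$ through $\psi$, $\psi'$ and $\xi=\ju^2\CH(m\psi)'$. We put
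\[
z=(\psi,\ \psi'/\ju,\ \xi),\qquad \zeta=(\psi,\ \psi',\ \ju\xi).
\]
From $u\CH q=\CH(uq)+\int q$ we get
\begin{equation}\label{xi}
\xi=\xi_1-\bar h,\qquad \xi_1=\CH\big(\ju^2\CR(\mu h)'\big),\qquad \bar h(t,x)=\int\mu h\,dv .
\end{equation}

\begin{lemma}\label{psilem}
Let $|W'|\lesssim W$ and $n\le N$. Then
\begin{gather}
\|\ju W|\psi|_n\|+\|W|\psi'|_n\|\lesssim\|W|h|_n\|,\qquad
\|\ju W|\psi'|_n\|\lesssim\|W|\na h|_n\|,\label{Z1}\\
\sum_{|I|\le4}\|\ju W\Omega\pa^I\psi\|\lesssim\sum_{|I|\le4}\big(\|W\Omega\pa^Ih\|+\|W\pa^Ih\|\big).\label{Z2}
\end{gather}
If $V=V(\omega,u)$ is bounded in $L^2(Z)\cap L^\infty(Z)$, then
\begin{equation}\label{Z3}
\|V|\xi|_n\|\lesssim\|\mu^{3/4}|h|_n\| .
\end{equation}
\end{lemma}

\begin{proof}
If $P(\omega,y)$ is a polynomial, integration by parts on $\omega^\perp$ gives $YS(Pf)=S(PYf)+S((\na_yP-yP)f)$. Hence, with polynomials $P_\gamma$,
\begin{equation}\label{comm}
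\pa^I\psi=S\pa^Ih+\sum_{0<\gamma\le\beta}S\big(P_\gamma\,\pa_x^\alpha Y^{\beta-\gamma}h\big).
\end{equation}
Moreover $S(Pf)'=S(P\,\omega\cdot\na f)$, and $\Omega S(Pf)=S(P\Omega f)+S(\tilde Pf)$ with another polynomial $\tilde P$. The first bound in \eqref{R2}, with weights $W\tau^{|\alpha|}$ or $W$, now gives all of \eqref{Z1} and \eqref{Z2} except the estimate of $\|W|\psi'|_n\|$. For that one, differentiate \eqref{comm} in $u$. On the first term use the second bound in \eqref{R2}. On the others, which are of lower order, use the first bound and \eqref{dv}.

For \eqref{Z3}, note that $\tau(|u|)\lesssim\jt\lesssim\jv\tau(|v|)$ for all $u$ and $v$. The $L^2$ bound for $\CH$ and \eqref{planch} below give $\||\xi_1|_n\|\lesssim\|\mu^{3/4}|h|_n\|$. Also $\pa^I\bar h=\int\pa^I(\mu h)\,dv$. So $|\bar h|_n$ is dominated by a function of $x$ alone, whose $L^2(\T^3)$ norm obeys the same bound.
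\end{proof}

\subsection{The non-linear coefficients}
The growth of $\CJ$ is cancelled by the factor $m$ in $a$. At $h=0$ this was found in \cite{S}.

\begin{lemma}\label{struct}
For $|z|$ small we have $\Psi\notin(-\infty,0]$ and
\begin{equation}\label{aform}
a=\kappa(u)+\tilde a,\qquad \tilde a=\ju^{-1}\rho\ \zeta\cdot G(u,z).
\end{equation}
The function $\kappa$ is even, $\kappa\approx\rho$, and $|\kappa^{(j)}|\lesssim\ju^{-3-j}$ for each $j$.
\end{lemma}

\begin{proof}
As in \eqref{xi}, $\xi_0:=\ju^2\CH m'=\CH(\ju^2m')-1$. So $\xi_0+1$ is a symbol of order $-1$. Also $\xi_0$ is even and $\xi_0(0)=1$. We have $\Psi=\Psi_1+i\Psi_2$ with
\[
\Psi_1=\ju^{-2}(\xi_0+z_3),\qquad \Psi_2=\pi m\,\{u(1+z_1)-\ju z_2\}.
\]
Let $K=k_0^2$. Fix $u_0$ so large that, for $|u|\ge u_0$ and $|z|$ small, we have $-\Psi_1\approx u^{-2}$, $|\Psi_1|\le K/2$ and $|\Psi_2|\approx m|u|$. With $T(s)=s^{-1}\arctan s$, direct integration gives
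\begin{gather*}
2\CJ=\int_0^K\frac{s\,ds}{|s+\Psi|^2}=\frac{\pi|\Psi_1|}{|\Psi_2|}+E,\\
E=\log\frac{|K+\Psi|}{|\Psi|}+\frac{\Psi_1}{K+\Psi_1}T\Big(\frac{\Psi_2}{K+\Psi_1}\Big)-T\Big(\frac{\Psi_2}{\Psi_1}\Big).
\end{gather*}
The function $E$ and its derivatives in $(u,z)$ grow at most polynomially in $u$. Hence
\[
a=\frac{|\xi_0+z_3|}{2|u|\ju^2}\cdot\frac{1+z_1}{1+z_1-z_2\ju/u}+\frac12m(1+z_1)E .
\]
The last term decays rapidly, and the first does not depend on $z_1$ when $z_2=0$. With $\kappa=a|_{z=0}$, this proves the lemma for $|u|\ge u_0$.

At $z=0$, $\Psi_2$ vanishes only at $u=0$, where $\Psi=1$. So for $|u|\le u_0+1$ and $|z|$ small, $\Psi$ stays in a compact subset of $\mathbb C\setminus(-\infty,0]$. There $\CJ$ is smooth and positive, and \eqref{aform} is Taylor's formula.
\end{proof}

Let $\sigma=A[\kappa]$, so that $\sigma e\cdot e\approx|e|_\sigma^2$, and let $\CA f=(\na-v)\cdot\sigma\na f$. We freeze the coefficients of \eqref{heq} at a given $h$ and consider
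\begin{equation}\label{feq}
\begin{split}
\pa_tf+v\cdot\na_xf&=(\na-v)\cdot\big\{A[a]\na f-(1+f)\CR^*[\omega\,ap']\big\}\\
&=\CA f+\na\cdot(A[\tilde a]\na f)-c\cdot\na f+(1+f)s .
\end{split}
\end{equation}
Here $c=\CR^*[\omega q_0]$ and $s=\CR^*[q_1'+q_2]$, with
\[
q_0=u\tilde a+ap',\qquad q_1=u\kappa p-ap',\qquad q_2=u\tilde ap'-(u\kappa)'p .
\]
Let $\Theta$ stand for any expression $\zeta\cdot G(u,z)$. By Lemma \ref{struct},
\begin{equation}\label{forms}
\tilde a=\rho G_0,\quad ap'=\rho\Theta,\quad q_0=\rho\Theta,\quad q_1=\ju\rho G_0,\quad q_2=\rho(\psi'\Theta+G_0).
\end{equation}
We will bound these coefficients by the functionals
\begin{gather*}
\CK=\sqrt\CD+\jt^{-7/12}\sqrt\CE,\qquad \CL=\CL_0+\jt^{-7/12}\CK,\\
\CL_0(h)=\sum_{n\le N}\big(\|w_n\rho|h|_n\|+\|\ju w_n\rho|\psi'|_n\|\big)+\sum_{|I|\le4}\|\jv^{-4/5}\rho\,\Omega\pa^Ih\| .
\end{gather*}
By \eqref{sig}, $|\Omega g|\lesssim\jv^{3/2}|\na g|_\sigma$. Together with \eqref{Z1} this shows that
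\begin{equation}\label{Lcrude}
\CL\lesssim\CK\lesssim\sqrt\CD+\sqrt\CE .
\end{equation}

\begin{proposition}\label{coef}
Let $\theta_1$ be small, and assume that
\begin{equation}\label{H}
\tn h\le\theta\le\theta_1,\qquad \iint\mu h\,dv\,dx=0 .
\end{equation}
Then $|z|\lesssim\theta$, so Lemma \ref{struct} applies. For $J=(\alpha,\beta)$ with $j=|J|\le N$ put
\[
\mathsf A_J=\tau^{|\alpha|}\sup|A[\pa^J\tilde a]e\cdot e'|,\qquad \mathsf c_J=\tau^{|\alpha|}\sup|\pa^Jc\cdot e|,
\]
where the suprema are over $|e|_\sigma=|e'|_\sigma=1$.

(1) If $j\le200$, then $\mathsf A_J\lesssim\theta\jv^{\delta j}$ and $\mathsf c_J\lesssim\CK(h)\jv^{\delta j}$.

(2) If $j>200$, then for every $v_0$
\[
\|\mathsf A_J\|_{L^2(\T^3\times B(v_0))}\lesssim\theta\langle v_0\rangle^{\delta j-1/4},\quad
\|\mathsf c_J\|_{L^2(\T^3\times B(v_0))}\lesssim\CK(h)\langle v_0\rangle^{\delta j-1/4}.
\]

(3) We have $\sum_{n\le N}\|w_n|s|_n\|+\|\jv^{1/8}s\|_\infty\lesssim\CL(h)$.
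\end{proposition}

\begin{proof}
Inside $\CR^*$ we always have $|u|\le|v|$, and hence $\tau(|v|)\le\tau(|u|)$.

\textit{Step 1. Pointwise bounds.} Let
\[
M=\min\{\ju,\ 1+\ju^{3/2}\jt^{-7/12}\}.
\]
We claim that
\begin{equation}\label{pt}
|z|_j\lesssim\theta\ju^{(\delta j-1/12)_+}\quad(j\le200),\qquad |\zeta|\lesssim\theta M .
\end{equation}
By \eqref{S3} and \eqref{comm}, $|\psi|_j\lesssim\theta\ju^{\delta j-1/10}$ for $j\le202$. With \eqref{dv} this bounds $z_1$ and $z_2$. Next, from $\tau\ge\max\{1,t/\ju\}$ we get
\begin{equation}\label{tM}
1+t\tau^{-2}\lesssim\ju^{1/12}M .
\end{equation}
On the torus $\|\na_x\psi\|_{L^\infty_x}\lesssim\|\na_x^2\psi\|_{L^\infty_x}$. Therefore
\[
|\psi'|\le|Y\psi|+t|\na_x\psi|\lesssim(1+t\tau^{-2})\sup_x|\psi|_2\lesssim\theta M .
\]
For $\xi$ we use \eqref{xi}, \eqref{S3}, \eqref{dv} and $\|\CH q\|_{L^\infty(\R)}\lesssim\|q\|_{H^1(\R)}$. They give $|\xi_1|_j+|\bar h|_j\lesssim\theta$ for $j\le200$. Commuting one more factor $u$ with $\CH$ gives $\ju|\xi_1|\lesssim\theta$. Since $\bar h$ has mean zero, $|\bar h|\lesssim\|\na_x^2\bar h\|_\infty\lesssim\theta\jt^{-2}$, and $\ju\jt^{-2}\le M$. This proves \eqref{pt}.

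It follows from \eqref{T1} and \eqref{T2} that, for slowly varying $W$,
\begin{equation}\label{Th}
|\Theta|\lesssim M,\qquad \|W|\Theta|_n\|\lesssim\|W|\zeta|_n\|+\|WM|z|_n\| .
\end{equation}

\textit{Step 2. The matrix $A[\tilde a]$.} For $j\le200$, \eqref{pt} gives $|\tilde a|_j\lesssim\theta\rho\ju^{\delta j}$. The bound on $\mathsf A_J$ then follows from the Cauchy--Schwarz inequality in $\omega$.

Let $j>200$. By \eqref{sig}, $(\omega\cdot e)^2\lesssim\jv\ju^2|e|_\sigma^2$ when $u=\omega\cdot v$. So Cauchy--Schwarz gives $\mathsf A_J^2\lesssim\jv\,\CR^*[\ju^{-1}|G_0|_j^2]$. Since $\delta j\ge1$, we have
\[
\jv\ju^{-1}\le\jv^{2\delta j-1/2}\big(\ju w_j(|u|)\big)^2\qquad(|u|\le|v|).
\]
By \eqref{slab} and \eqref{T2}, it remains to note that $\|\ju w_j|z|_j\|\lesssim\theta$. This follows from \eqref{Z1} and \eqref{Z3}, because $\ju w_j\le\ju^{-3/4}$.

\textit{Step 3. The drift $c$.} By Cauchy--Schwarz, $\mathsf c_J^2\lesssim\CR^*[\rho|\Theta|_j^2]$. Take
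\[
W=e^{-|u-\omega\cdot v_0|}\rho^{1/2}\min\{1,\ju w_j\}.
\]
Then \eqref{slab} and \eqref{Th} give, for every $j\le N$,
\[
\|\mathsf c_J\|_{L^2(\T^3\times B(v_0))}\lesssim\langle v_0\rangle^{(\delta j-1/4)_+}\big(\|W|\zeta|_j\|+\|WM|z|_j\|\big).
\]
The last factor is $O(\CK)$. Indeed, $\ju W$ is bounded in $L^2\cap L^\infty$, so \eqref{Z3} covers the terms with $\xi$. For the other terms use \eqref{Z1} and $\rho^{1/2}M\le\rho^{1/2}+\jt^{-7/12}$. This completes (2). It also completes (1), by \eqref{S1} and $4\delta<1/4$.

\textit{Step 4. The source in $L^2$.} With $W=\ju w_n\rho$ we claim that
\begin{equation}\label{Lb}
\|WM|\Theta|_n\|+\|WM|\zeta|_n\|+\|WM^2|z|_n\|\lesssim\CL .
\end{equation}
By \eqref{Th}, only the last two norms need to be considered. Since $\ju^2W\le\ju^{-3/4}$, the terms with $\xi$ are $O(\CL_0)$ by \eqref{Z3}. For the others use \eqref{Z1} and
\[
\rho M\le\rho+\rho^{1/2}\jt^{-7/12},\qquad \rho M^2\lesssim\rho+\jt^{-7/6}.
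\]
Now \eqref{forms}, \eqref{T1}, \eqref{T2} and \eqref{Lb} give
\begin{equation}\label{q12}
\|w_n|q_1|_n\|+\|\ju w_n|q_2|_n\|\lesssim\CL .
\end{equation}
By \eqref{R1}, $\|w_n|s|_n\|\lesssim\CL$.

\textit{Step 5. The source in $L^\infty$.} Write $s=s_1+s_2$, where
\[
s_1=\CR^*[(u\kappa p)'],\qquad s_2=\CR^*q_3,\qquad q_3=q_2-(ap')'.
\]
We apply \eqref{S2} with $l=4/5$, then \eqref{R1}, then \eqref{Z2}. Since $|\psi|_4\lesssim\theta$,
\[
\jv^{1/6}|s_1|\lesssim\sum_{|I|\le4}\big\|\ju^{1/5}\rho\,(|\pa^I\psi|+|\Omega\pa^I\psi|)\big\|\lesssim\CL_0 .
\]
For $s_2$ we use $|\CR^*q|^2\lesssim\jv^{-1/4}\CR^*[\ju^{1/4}q^2]$. By \eqref{S1} and \eqref{slab},
\[
\jv^{1/8}|s_2|\lesssim\sum_{|I|\le4}\|\ju^{1/8}\pa^Iq_3\| .
\]
The part $q_2$ is covered by \eqref{q12}. For the other part, write $\pa_u=\omega\cdot(Y-t\na_x)$, and use the Poincar\'e inequality in $x$ and \eqref{tM}. For $|I|\le4$ this gives
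\[
\|\ju^{1/8}\pa^I(ap')'\|\lesssim\|\ju^{1/8}(1+t\tau^{-2})|ap'|_6\|\lesssim\|\ju w_6\rho M|\Theta|_6\|,
\]
because $\frac18+\frac1{12}\le\frac14-6\delta$. We conclude by \eqref{Lb}.
\end{proof}

We record some cruder consequences of \eqref{pt}, \eqref{forms} and \eqref{dv}:
\begin{equation}\label{crude}
|a'|+|q_0|\lesssim\ju^{-2},\qquad |q_1'|+|q_2|\lesssim\ju^{-1},\qquad \mathsf c_0+|s|\lesssim1 .
\end{equation}

\subsection{The iteration}

\begin{lemma}\label{lin}
Let $\theta_1$ be small. There is a functional $\tilde\CE\approx\CE$ with the following property. Suppose that $h$ satisfies \eqref{H} on $[t_0,t_1]$, with $\CD(h)\in L^1_t$, and that $\tn{f(t_0)}<\infty$. Then \eqref{feq} has a unique solution with $\tn f\in L^\infty_t$ and $\CD(f)\in L^1_t$. It satisfies
\begin{multline}\label{E1}
\frac d{dt}\tilde\CE(f)+\la\CD(f)\lesssim\CK(h)^2\CE(f)\\
+\big\{\CL(f)+(1+\tn f)\CL(h)\big\}\sqrt{\CE(f)}
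\end{multline}
and
\begin{equation}\label{E2}
\|\jv^{1/8}f(t)\|_\infty\le\|\jv^{1/8}f(t_0)\|_\infty+C\int_{t_0}^t\big\{\CL(f)+(1+\tn f)\CL(h)\big\}.
\end{equation}
\end{lemma}

\begin{proof}
We first prove the estimates. Let $I=(\alpha,\beta)$, $n=|I|\le N$ and $g=\pa^If$. Apply $\pa^I$ to \eqref{feq} and test with $W_I^2g$. The transport term drops out.

For the time derivative of the weight, note that $\pa_tW_I^2\lesssim t^2\rho\,\tau^{-2}W_I^2$, and that it vanishes if $\alpha=0$. If $\pa^I=\pa_{x_i}\pa^J$, then $tg=Y_i\pa^Jf-\pa_{v_i}\pa^Jf$. Hence
\begin{equation}\label{enh}
\iint g^2\,\pa_tW_I^2\lesssim\CD_{(\alpha-e_i,\beta+e_i)}+\CD_{(\alpha-e_i,\beta)} .
\end{equation}

For the operator $\CA$, integration by parts gives
\[
\int W_I^2g\,\CA g=-\int W_I^2\,\sigma\na g\cdot\na g+\frac12\int g^2\,\na\cdot\big\{\sigma(vW_I^2+\na W_I^2)\big\}.
\]
Here $\sigma v=\la_1v$ with $\la_1=4\pi|v|^{-3}\int_0^{|v|}u^2\kappa\,du\approx\nu$, so that $\na\cdot(\la_1v)=4\pi\kappa$. Also $\na W_I^2=\chi vW_I^2$, where $\chi\le-\frac32\jv^{-2}$ and $|\chi|+|v\cdot\na\chi|\lesssim\jv^{-2}$ uniformly in $t$. The divergence above is therefore at most $(-\frac32\la_1+C\rho)W_I^2$, and
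\begin{equation}\label{coer}
\iint W_I^2g\,\CA g\le-\la\CD_I+C\CL_0(f)\sqrt{\CE(f)} .
\end{equation}
For $\gamma>0$ we have $\pa_v^\gamma\sigma=A[\omega^\gamma\kappa^{(|\gamma|)}]$. Thus $|\pa_v^\gamma\sigma\,e\cdot e'|\lesssim|e|_\sigma|e'|_\sigma$. The formula for $\la_1$ gives $|\pa_v^\gamma(\la_1v)|\lesssim\nu$. Moreover
\begin{equation}\label{test}
|\na(W_I^2g)|_\sigma\lesssim W_I^2\big(|\na g|_\sigma+\sqrt\nu|g|\big).
\end{equation}
So $[\pa^I,\CA]f$ contributes at most $C\sum_{\beta'<\beta}(\CD_{(\alpha,\beta')}\CD_I)^{1/2}$.

The indices $(\alpha,\beta')$, and those in \eqref{enh}, all have a smaller value of $2|\alpha|+|\beta|$ than $I$. These terms are therefore absorbed if we take
\[
\tilde\CE=\sum_{|I|\le N}\eta^{2|\alpha|+|\beta|}\|W_I\pa^If\|^2
\]
with $\eta=\eta(N,k_0)$ small.

We turn to the terms with $\tilde a$ and $c$. For $J\le I$ put $j=|J|$ and $U_J=\jv^{-\delta j}W_{I-J}|\na\pa^{I-J}f|_\sigma$. By the Leibniz rule and \eqref{test}, these terms are bounded by
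\[
C\sum_{J\le I}\Big(\|\mathsf A_JU_J\|\sqrt{\CD(f)}+\|\mathsf c_JU_J\|\sqrt{\CE(f)}\Big).
\]
If $j\le200$ we use Proposition \ref{coef}(1). If $j>200$ we cover $\R^3$ by unit balls $B(v_0)$ with bounded overlap. Since $n-j+4\le N$ and $4\delta<1/4$, \eqref{S1} gives
\[
\sum_{v_0}\langle v_0\rangle^{2\delta j-1/2}\sup_{\T^3\times B(v_0)}U_J^2\lesssim\CD(f),
\]
and we use Proposition \ref{coef}(2). In both cases the bound is
\[
C\theta\,\CD(f)+C\CK(h)\sqrt{\CD(f)\CE(f)} .
\]
Lastly, \eqref{T1} and Proposition \ref{coef}(3) give $\|w_n|(1+f)s|_n\|\lesssim(1+\tn f)\CL(h)$. For $\theta_1$ small this proves \eqref{E1}.

For \eqref{E2}, write the right side of \eqref{feq} as
\[
A[a]:\na^2f+d\cdot\na f+(1+f)s,\qquad d=\CR^*[\omega(a'-u\kappa-q_0)].
\]
By \eqref{crude}, $|d|\lesssim1$ and $|d\cdot v|\lesssim\nu\jv^2$. Also $0\le A[a]\lesssim\jv^{-1}$. Hence $g=\jv^{1/8}f$ solves
\[
\pa_tg+v\cdot\na_xg=A[a]:\na^2g+\tilde d\cdot\na g+O(\nu)g+\jv^{1/8}(1+f)s
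\]
with $\tilde d$ bounded. By \eqref{S2} with $l=19/5$, we have $\|\nu g\|_\infty\lesssim\CL_0(f)$. The maximum principle and Proposition \ref{coef}(3) now give \eqref{E2}.

To construct $f$, add $\varsigma(\Delta_x+\Delta_v)f$ to the right side of \eqref{feq}. The equation becomes linear and uniformly parabolic. The added term commutes with $\pa^I$, and it only adds $C\varsigma\CE(f)$ and $C\varsigma\|g\|_\infty$ to the estimates. The maximum principle and \eqref{crude} bound $\|f\|_\infty$ first. Gr\"onwall's inequality then bounds the other norms uniformly in $\varsigma$, and we let $\varsigma\to0$. For the limit, the bounds above show that $(\pa_t+v\cdot\na_x)\pa^If$ is the sum of an element of the dual of the space normed by $(\int\CD_I\,dt)^{1/2}$ and an element of $L^1_tL^2(W_I^2)$. The energy identity is therefore justified by mollification in $x$ and truncation in $v$. Its case $I=0$ gives uniqueness.
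\end{proof}

\begin{theorem}\label{local}
There are $T_0,\theta_2,C_1>0$, independent of $t_0\ge0$, such that the following holds. If $\tn{h(t_0)}\le\theta_2$ and $\iint\mu h(t_0)=0$, then \eqref{heq} has a classical solution on $[t_0,t_0+T_0]$ with
\begin{equation}\label{locb}
\sup_t\tn h^2+\int\CD(h)\,dt\le C_1^2\tn{h(t_0)}^2 .
\end{equation}
It satisfies \eqref{E1} and \eqref{E2} with $f=h$. On any time interval there is at most one solution with given data that satisfies \eqref{H}.
\end{theorem}

\begin{proof}
Put $e=\tn{h(t_0)}$ and $h^0=0$. Let $h^{n+1}$ solve \eqref{feq} with $h=h^n$ and with the given data. The first form of \eqref{feq} shows that $\iint\mu h^{n+1}=0$. Suppose that $h^n$ obeys \eqref{locb}, and let $X^2$ be the left side of \eqref{locb} for $h^{n+1}$. For $T_0\le1$, Lemma \ref{lin} and \eqref{Lcrude} give
\[
X^2\lesssim e^2+C_1^2e^2X^2+\sqrt{T_0}\,\big(X^2+C_1^2e^2\big).
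\]
Choosing $C_1$ large, and then $T_0$ and $\theta_2$ small, we get $X\le C_1e\le\theta_1$.

Next let $h_1,h_2$ satisfy \eqref{H}, and let $f_1,f_2$ be corresponding solutions of \eqref{feq} with $\tn{f_i}\le1$. Denote differences by $[\![\cdot]\!]$. By \eqref{forms},
\[
|[\![\tilde a]\!]|+|[\![q_0]\!]|+|[\![q_1]\!]|+|[\![q_2]\!]|\lesssim\ju^{-1}|[\![z]\!]| .
\]
By Lemma \ref{psilem}, $\|w_0[\![z]\!]\|\lesssim\|w_0[\![h]\!]\|$. So by \eqref{R1}, the differences of $A[\tilde a]$, $\na A[\tilde a]$, $c$ and $s$ are all $O(\|w_0[\![h]\!]\|)$ in the norm $\|w_0\,\cdot\|$. By \eqref{S3}, $|\na f_2|+|\na^2f_2|\lesssim\jt^2$. The energy estimate with $I=0$, together with \eqref{crude}, thus gives
\[
\frac d{dt}\|w_0[\![f]\!]\|^2\lesssim\|w_0[\![f]\!]\|^2+\jt^4\|w_0[\![h]\!]\|^2 .
\]
This proves uniqueness. By Picard's argument it also shows that $w_0h^n$ converges in $L^\infty_tL^2$ on the whole interval. By interpolation, $h^n$ converges locally uniformly with several derivatives. The limit is a classical solution that obeys \eqref{locb}, and Lemma \ref{lin} applies to it.
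\end{proof}

\section{Decay in the Maxwellian weighted norm}\label{sec:decay}

The linearized collision operator is
\[
Lf=-(\na-v)\cdot\big\{\sigma\na f-\CR^*[\omega\kappa(Sf)']\big\}.
\]
Let $\langle\cdot,\cdot\rangle$ be the inner product of $L^2(\mu\,dv)$. Let $\FP$ be the orthogonal projection onto the span of $1,v,|v|^2$, which is the null space of $L$. Put
\[
|f|_D^2=\int\mu\big(|\na f|_\sigma^2+\nu\jv^2f^2\big)\,dv .
\]
We use the coercivity estimate of Strain \cite{S}. In our variables it reads
\begin{equation}\label{strain}
\langle Lf,f\rangle\ge\la\,|f-\FP f|_D^2 .
\end{equation}
To control $\FP f$ we use the usual interaction functional; compare \cite{D} and \cite[Section 3]{SZ}.

\begin{lemma}\label{macro}
There is a quadratic form with $|\CI(f)|\lesssim\|\sqrt\mu f\|^2$ such that, if $\pa_tf+v\cdot\na_xf=g$, $\FP g=0$ and $\int\FP f\,dx=0$, then
\[
\frac d{dt}\CI(f)+\la\|\sqrt\mu\,\FP f\|^2\lesssim\sum_{|\gamma|\le4}\int\big(\langle f-\FP f,v^\gamma\rangle^2+\langle g,v^\gamma\rangle^2\big)\,dx .
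\]
\end{lemma}

\begin{proof}
Take a Fourier mode $k\ne0$, and let $r_k$ be the sum of the moduli of the moments on the right. Write $\FP\hat f=f_0+f_1\cdot v+f_2(|v|^2-3)$, and let
\[
f_3=\langle\hat f,\,v\otimes v-\tfrac13|v|^2\mathrm{Id}\rangle,\qquad f_4=\tfrac1{10}\langle\hat f,(|v|^2-5)v\rangle .
\]
Then $f_3,f_4=O(r_k)$. Each of the following is $O(|k|r_k)$:
\begin{gather*}
\pa_tf_0+ik\cdot f_1,\qquad \pa_tf_1+ik(f_0+2f_2),\qquad \pa_tf_2+\tfrac i3k\cdot f_1,\\
\pa_tf_3+i\big(k\otimes f_1+f_1\otimes k-\tfrac23k\cdot f_1\,\mathrm{Id}\big),\qquad \pa_tf_4+ikf_2 .
\end{gather*}
For small $\eta>0$, the time derivative of
\[
|k|^{-2}\operatorname{Re}\big(f_4\cdot\overline{ikf_2}+f_3:\overline{ik\otimes f_1}+\eta f_1\cdot\overline{ikf_0}\big)
\]
is therefore at most $-\la(|f_0|^2+|f_1|^2+|f_2|^2)+Cr_k^2$. Now sum over $k$.
\end{proof}

In the rest of this section and in the next one, $h$ is a solution on $[0,T]$ obtained by repeated use of Theorem \ref{local}. Its data are as in Theorem \ref{main}, and
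\begin{equation}\label{apriori}
\theta:=\sup_{0\le t\le T}\tn{h(t)}\le\theta_1 .
\end{equation}

\begin{proposition}\label{decay}
Let $R(t)=(\jt\log(e+t))^{1/3}$. If $\theta_1$ is small, then
\[
\CG(h(t))\lesssim\min\big\{\epsilon^2,\ \theta^2e^{-\la R(t)^2}\big\}.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{struct}, equation \eqref{heq} has the form
\begin{gather*}
\pa_th+v\cdot\na_xh+Lh=(\na-v)\cdot\int_{\mathbb S^2}\omega\,\rho(|u|)\,\CN\,d\omega,\\
\CN=G_0\,\omega\cdot\na h+G_0\,\psi'+G\,h\psi',
\end{gather*}
where $u=\omega\cdot v$. Collisions conserve mass, momentum and energy. So $\FP$ annihilates the right side, and \eqref{cons} persists.

We have $|z|+|h|\lesssim\theta$, $|\na h|\lesssim\theta\jv$ and $|\psi'|\lesssim\theta\ju$. At fixed $(v,\omega)$, the Moser inequalities in $x$ give
\[
\|\CN\|_{H^N_x}\lesssim\theta\big(\|\omega\cdot\na h\|_{H^N_x}+\jv\|z\|_{H^N_x}+\ju\|h\|_{H^N_x}\big).
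\]
Let $\|\cdot\|_*$ be the $L^2$ norm for the measure $\mu(v)\rho(|u|)\,dv\,d\omega$. Then
\[
\|\omega\cdot\na h\|_*+\|\ju h\|_*\approx|h|_D,\qquad \|\jv z\|_*\approx\|\ju z\|_* .
\]
For this measure, $S$ is the conditional expectation given $(\omega,u)$. Hence $\|\ju\psi\|_*\le\|\ju h\|_*$ and $\|\psi'\|_*\le\|\omega\cdot\na h\|_*$. The proof of \eqref{Z3} gives $\|\ju\xi\|_*\lesssim|h|_D$. These bounds are linear in $h$, so they also apply to $\pa_x^\alpha h$. With $D=\sum_{|\alpha|\le N}\int|\pa_x^\alpha h|_D^2\,dx$, we obtain
\[
\sum_{|\alpha|\le N}\int\|\pa_x^\alpha\CN\|_*^2\,dx\lesssim\theta^2D .
\]

Now apply $\pa_x^\alpha$ to the equation, test with $\mu\,\pa_x^\alpha h$, and use \eqref{strain}. The non-linear term contributes $O(\theta D)$. Add a small multiple of the inequality of Lemma \ref{macro} for $\pa_x^\alpha h$, noting that $|\langle Lf,v^\gamma\rangle|\lesssim|f-\FP f|_D$. For $\theta_1$ small we find $\tilde\CG\approx\CG$ with
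\[
\frac d{dt}\tilde\CG+\la D\le0 .
\]
In particular $\CG\lesssim\epsilon^2$.

Let $R\ge2$. For $|v|\le R$ we have $\nu\jv^2\gtrsim R^{-1}\log R$. The region $|v|\ge R$ contributes at most $Ce^{-R^2/4}\CE$ to $\CG$. Therefore
\[
\frac d{dt}\tilde\CG+\la\frac{\log R}R\big(\tilde\CG-C\theta^2e^{-R^2/4}\big)\le0 .
\]
It follows that $\CG(t)\lesssim\theta^2(e^{-\la tR^{-1}\log R}+e^{-R^2/4})$. Choose $R=2R(t)$.
\end{proof}

\section{Non-linear energy inequalities}\label{sec:energy}

We now show that the right sides of \eqref{E1} and \eqref{E2} are integrable in time.

\begin{lemma}\label{split}
For every $R\ge2$,
\[
\CL_0\lesssim(R^3\log R)^{-1/2}\sqrt\CD+\jt^Ce^{2R^2}\sqrt\CG .
\]
\end{lemma}

\begin{proof}
We split each norm in $\CL_0$ at $r=R$. For $r\ge R$ we have
\[
\rho\lesssim(R^3\log R)^{-1/2}\sqrt\nu,\qquad \jv^{-4/5}\rho|\Omega g|\lesssim R^{-3/2-3/100}w_4|\na g|_\sigma .
\]
By the second bound in \eqref{Z1}, these parts are $O((R^3\log R)^{-1/2}\sqrt\CD)$.

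Let $W=\min\{1,e^{R-r}\}$. By the first bound in \eqref{Z1} and by \eqref{dv}, the parts with $r\le R$ are at most
\[
C\|W|h|_N\|\lesssim e^{-R/2}\sqrt\CD+\jt^N\sum_{|\alpha|+|\beta|\le N}\|\pa_x^\alpha\pa_v^\beta h\|_{L^2(\T^3\times B_{2R})},
\]
where $B_{2R}=\{|v|<2R\}$. We interpolate in $v$ for each Fourier mode in $x$. Since $|\alpha|(N+1)/(N+1-|\beta|)\le N$, for any $0<\eta\le1$ the last sum is at most
\[
C\eta\|h\|_{L^2_xH^{N+1}(B_{2R})}+C\eta^{-N}\|h\|_{H^N_xL^2(B_{2R})}\lesssim\eta R^{C_*}\sqrt\CD+\eta^{-N}e^{R^2}\sqrt\CG .
\]
Here we used \eqref{dv} again, and $C_*$ depends only on $N$. Take $\eta=R^{-C_*-2}\jt^{-N}$.
\end{proof}

\begin{proposition}\label{energy}
Let $g(t)=\jt^{-1}(\log(e+t))^{-2}$. If \eqref{apriori} holds with $\theta_1$ small, then
\begin{gather}
\CL\lesssim\sqrt{g\CD}+g\,\big(\sqrt\CE+\sqrt{\epsilon\theta}\big),\label{F1}\\
\frac d{dt}\tilde\CE+\la\CD\lesssim g\,(\CE+\epsilon\theta).\label{F2}
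\end{gather}
\end{proposition}

\begin{proof}
The geometric mean of the two bounds in Proposition \ref{decay} gives
\[
\sqrt\CG\lesssim\sqrt{\epsilon\theta}\,e^{-\la_0R(t)^2}
\]
for some $\la_0>0$. Apply Lemma \ref{split} with $R=\max\{2,\frac12\sqrt{\la_0}\,R(t)\}$. Then
\[
(R^3\log R)^{-1}\lesssim g(t),\qquad \jt^Ce^{2R^2-\la_0R(t)^2}\lesssim g(t).
\]
As $\jt^{-7/6}\lesssim g(t)$, this proves \eqref{F1}.

Now use \eqref{E1} with $f=h$. We have $\CK^2\CE\lesssim\theta^2(\CD+g\CE)$. By \eqref{F1}, for any $\eta>0$,
\[
\CL\sqrt\CE\le\eta\CD+C_\eta\,g\,(\CE+\epsilon\theta).
\]
Absorbing the terms with $\CD$ gives \eqref{F2}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{main}]
Fix $\theta_1$ small enough for all of the results above. At $t=0$ we have $Y=\na_v$ and $\tau=1$, so $\tn{h_0}\approx\epsilon$.

\textit{Step 1. The a priori bound.} Suppose that \eqref{apriori} holds. Since $\int_0^\infty g\,dt<\infty$, Gr\"onwall's inequality and \eqref{F2} give
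\[
\sup_{[0,T]}\CE+\int_0^T\CD\,dt\lesssim\epsilon^2+\epsilon\theta .
\]
By \eqref{F1} and Cauchy--Schwarz, $\int_0^T\CL\,dt\lesssim\epsilon+\sqrt{\epsilon\theta}$. By \eqref{E2}, the same bound holds for $\sup_{[0,T]}\|\jv^{1/8}h\|_\infty$. Thus $\theta\lesssim\epsilon+\sqrt{\epsilon\theta}$. It follows that
\begin{equation}\label{final}
\theta^2+\int_0^T\CD\,dt\le C_0^2\epsilon^2,
\end{equation}
with $C_0$ independent of $T$.

\textit{Step 2. Continuation and decay.} Choose $\theta_0$ so that $C_0\theta_0\le\theta_2$ and $C_0C_1\theta_0\le\theta_1$. Suppose that \eqref{final} holds on $[0,T]$, as it does for $T=0$. Theorem \ref{local} extends the solution to $[0,T+T_0]$, where \eqref{apriori} still holds. By Step 1, \eqref{final} holds there as well. By induction the solution is global and satisfies \eqref{bound}.

Uniqueness is part of Theorem \ref{local}, and $F>0$ because $|h|\le\theta_1<1$. Statement (1) follows from Proposition \ref{coef} and Lemma \ref{struct}. Statement (2) follows from Proposition \ref{decay} with $\theta\le C_0\epsilon$.
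\end{proof}

\appendix
\section{Weighted bounds for the Radon transform}\label{app}

By the Fourier slice theorem, $\|(\CR f)'\|_{L^2(Z)}^2=8\pi^2\|f\|_{L^2(\R^3)}^2$. On $\{|u|>r_0\}$, the function $\CR f$ depends only on the values of $f$ in $\{|v|>r_0\}$. Write a non-decreasing weight $V\ge0$ as a superposition of the indicators of such sets. We obtain
\begin{equation}\label{planch}
\int_ZV(|u|)\,|(\CR f)'|^2\,d\omega\,du\le8\pi^2\int_{\R^3}V(|v|)\,f^2\,dv .
\end{equation}

\begin{proof}[Proof of Lemma \ref{radon}]
The first bound in \eqref{R1} is the dual of \eqref{planch} with $V=W^{-2}$. For $f\in C_c^\infty$, Hardy's inequality in $u$ and \eqref{planch} give
\[
\|\ju^{-1/4}\CR f\|\lesssim\|\ju^{3/4}(\CR f)'\|\lesssim\|\jv^{3/4}f\| .
\]
By duality this is the second bound in \eqref{R1} for $W=w_0$. The general case follows from $|W\CR^*q|\le w_0\,\CR^*[(W/w_0)|q|]$.

For \eqref{R2}, Cauchy--Schwarz gives
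\[
S(\langle y\rangle^l|f|)^2\lesssim\int_{\omega^\perp}f(u\omega+y)^2e^{-|y|^2/4}\,dy .
\]
Multiply by $\ju^2W^2$ and integrate over $Z$. With $r=|v|$ we have $|y|^2=r^2-u^2$, so the resulting weight on $f(v)^2$ is
\[
\frac{4\pi}r\int_0^r\ju^2W(u)^2e^{-(r^2-u^2)/4}\,du\lesssim\frac{\langle r\rangle^2W(r)^2}r\int_0^re^{(C-r/4)(r-u)}\,du\lesssim W(r)^2 .
\]
This is the first bound in \eqref{R2}. For the second, write
\[
(Sf)'=u\,Sf+m^{-1}\CR(\mu f)' .
\]
The first term has just been estimated. For the second, $W/m$ is comparable to a non-decreasing function, so \eqref{planch} applies with $V\approx(W/m)^2$.
\end{proof}

\end{document}
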